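\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{assumpt}{Assumptions}
\theoremstyle{definition}
\newtheorem{de}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\tH}{\widetilde H}
\newcommand{\pat}{\mathfrak{p}}
\newcommand{\tent}{t_{\textup{ent}}}
\newcommand{\TV}{\textup{TV}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
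\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}

\begin{document}

\title{Mixing cutoff for random walks on locally sparse graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a deterministic criterion for cutoff at the entropic time. Call a sequence of graphs locally sparse if, after the removal of a few edges, small vertex sets span barely more edges than vertices. On such graphs, under mild conditions on the degrees, we prove that the lazy random walk from a typical vertex has cutoff if and only if the product condition holds for bounded test functions. The cutoff then occurs at time $\log n/\hh$, where $\hh$ is the entropy of the walk on the universal cover. The sufficiency part extends to non-reversible chains and to growing degrees. For bounded-degree expanders with a quantitative form of sparsity, we determine the distance to equilibrium from every vertex, up to a time shift $O((\log\log n)^2)$, and we obtain a Gaussian profile from typical vertices. As applications, we prove cutoff on the giant component of inhomogeneous random graphs with a general kernel, on percolated pseudo-random graphs, and on weakly sparse undirected Chung--Lu graphs.
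\end{abstract}

\maketitle

\section{Introduction}

One of the basic questions about a large network is how long a random walk needs to forget its starting point. For sparse random graphs the same answer has appeared again and again. The distance to equilibrium falls abruptly from $1$ to $0$, which is the \emph{cutoff phenomenon} (see \cite{LPW,Sal}). It does so at the \emph{entropic time}, when the entropy of the walk on the local limit of the graph reaches $\log n$.

Lubetzky and Sly \cite{LS} proved this for random regular graphs. It was later established for the Erd\H os--R\'enyi giant component and for configuration models \cite{BLPS,BS}, for sparse random digraphs \cite{BCS18,BCS19}, for random lifts \cite{CK,BL}, for graphs with an added random matching \cite{HSS}, for graphs with communities \cite{HSaS}, and very recently for preferential attachment graphs \cite{SY}. Bianchi and Passuello \cite{BP} treated the Chung--Lu digraph with logarithmic degrees, and suggested that the same picture should hold for a wide class of undirected random graphs.

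These proofs rely on the law of the graph. Typically, the graph is revealed along the trajectory and coupled with a random tree, and this has to be redone for each model. It is natural to ask which property of the graph itself produces the cutoff. This is an instance of the search for model-independent criteria advocated in \cite{Sal}. Known deterministic criteria cover Ramanujan graphs \cite{LP,Her,Oz}, regular long-range expanders \cite{Alt}, and quotients of a fixed infinite graph with asymptotically optimal spectrum \cite{BL}. All of them require a homogeneous local structure. In another direction, Peres's \emph{product condition}, which asks that the relaxation time be negligible compared with the mixing time, characterizes cutoff for birth-and-death chains \cite{DLP} and on trees \cite{BHP}, but not on general expanders \cite{LS2}.

In this paper we isolate one elementary property which suffices: \emph{small sets of vertices span barely more edges than vertices}. For random graphs it is checked by a first moment computation. We show that on graphs with this property a weak form of the product condition is necessary and sufficient for cutoff from a typical vertex, and that the cutoff can only occur at the entropic time. No randomness, regularity or local limit is assumed.

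\subsection{Graph setting}

Let $G=G_n=(V,E)$ be a connected simple graph with $n$ vertices. All limits are taken as $n\to\infty$, possibly along a subsequence. For $S\subset V$, we write $e(S)$ for the number of edges inside $S$ and $\partial S$ for the set of edges leaving $S$.

\begin{de}
A graph is \emph{$(k,m)$-sparse} if $e(S)\le(1+1/k)|S|$ whenever $|S|\le m$. The sequence $(G_n)$ is \emph{locally sparse} if, for all $k\in\mathbb N$ and $\eta>0$, there is $\delta>0$ such that for large $n$ the graph $G_n$ can be made $(k,\delta n)$-sparse by deleting at most $\eta n$ edges.
\end{de}

\subsection{The random walk and its universal cover}

Let $P$ be an irreducible transition matrix on $V$, with stationary law $\pi$. We always assume that $G$ is the graph of $P$, meaning that distinct $x,y$ are adjacent if and only if $P(x,y)+P(y,x)>0$. The chain $(X_t)$ is stationary under $\bP$ and starts at $x$ under $\bP_x$. Times are rounded down to integers. Set
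\[
d_x(t):=\|P^t(x,\cdot)-\pi\|_{\TV},\qquad \bar d(t):=\sum_{x}\pi(x)\,d_x(t).
\]
We say that the chain has \emph{cutoff at time} $t_n\to\infty$ if, for every $\beta\in(0,1)$,
\[
\bar d((1-\beta)t_n)\to1\qquad\text{and}\qquad\bar d((1+\beta)t_n)\to0.
\]
This is cutoff from a typical vertex. It is the appropriate notion in our generality, since worst-case cutoff already fails on the Erd\H os--R\'enyi giant component (see \cite{BLPS}).

The main examples are the \emph{balanced walks}. Fix a constant $M$ and take weights $W(x,y)\in\{0\}\cup[1,M]$, $x\ne y$, such that $\sum_yW(x,y)=\sum_yW(y,x)=:W(x)$ for every $x$. Set
\[
P(x,x)=\frac12,\qquad P(x,y)=\frac{W(x,y)}{2W(x)}.
\]
Then $\pi(x)=W(x)/W(V)$, where $W(V):=\sum_xW(x)$. This class contains the lazy simple random walk on a graph and on an Eulerian digraph. The walk is reversible when $W$ is symmetric.

\subsubsection{\textbf{Entropy}}
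A path $\pat=(v_0,\dots,v_m)$ in $G$, of length $|\pat|=m$, is \emph{reduced} if $v_{j+2}\ne v_j$ for all $j$. The reduced paths from a given vertex form a tree, the universal cover of $G$. Let $Y_{s,t}$ be the reduced path obtained from $(X_s,\dots,X_t)$ by erasing holding steps and backtracks. Then $Y_t:=Y_{0,t}$ is the lift of the walk to the cover. For a reduced path $\pat$ starting at $x$, define its \emph{mass} at time $t$ by $q_t(\pat):=\bP_x(Y_t=\pat)$. We use the conditional Shannon entropies
\[
H_t:=H(X_t\mid X_0)\ \le\ \tH_t:=H(Y_t\mid X_0).
\]
The sequence $\tH_t$ is subadditive, so we may define
\begin{equation}\label{eq:h}
\hh:=\lim_{t\to\infty}\frac{\tH_t}t=\inf_{t\ge1}\frac{\tH_t}{t},\qquad \tent:=\frac{\log n}{\hh}.
\end{equation}
Both quantities are functions of the single matrix $P$.

\subsubsection{\textbf{Spectral gap}}
Let $\cE(f):=\frac12\bE[(f(X_1)-f(X_0))^2]$ and, for $a>0$,
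\[
\gamma:=\inf_f\frac{\cE(f)}{\var_\pi f},\qquad
\gamma(a):=\inf\{\cE(f):\ |f|\le1,\ \var_\pi f\ge a\}.
\]
Thus $\gamma$ is the usual spectral gap, and $\gamma(a)\ge a\gamma$. Unlike $\gamma$, the quantity $\gamma(a)$ ignores traps of small volume.

\subsection{Assumptions and main results}

\begin{assumpt}
We consider the following conditions on the graphs.
\begin{enumerate}
\item[(G1)] The sequence $(G_n)$ is locally sparse.
\item[(G2)] $\displaystyle\lim_{K\to\infty}\limsup_n\frac1n\sum_{x:\,\deg x>K}\deg x\,\log\deg x=0$.
\item[(G3)] $\liminf_n|E|/n>1$.
\end{enumerate}
\end{assumpt}

By (G2), we have $|E|=O(n)$ and $\max_x\deg x=o(n)$, and any $o(n)$ vertices meet only $o(n)$ edges. The next statement shows that $\tent$ has order $\log n$.

\begin{prop}\label{prop:entropy}
For balanced walks satisfying \textup{(G1)--(G3)}, the entropy $\hh$ is bounded away from $0$ and $\infty$. For the lazy simple random walk, if $(G_n)$ also converges locally, then $\hh$ converges to a constant which depends only on the local limit.
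\end{prop}

\begin{theorem}[Cutoff and the product condition]\label{thm:main}
For balanced walks satisfying \textup{(G1)--(G3)}, consider the following statements.
\begin{enumerate}
\item[(i)] $\gamma(a)\log n\to\infty$ for every $a>0$.
\item[(ii)] The walk has cutoff at time $\tent$.
\item[(iii)] The walk has cutoff at some time.
\end{enumerate}
Then \textup{(i)}$\Rightarrow$\textup{(ii)}$\Rightarrow$\textup{(iii)}. If the walks are reversible, the three statements are equivalent.
\end{theorem}

Following \cite{ABS}, call $(G_n)$ a \emph{large-set expander} if for every $a>0$ there is $b>0$ such that, for large $n$, $|\partial A|\ge bn$ whenever $an\le|A|\le(1-a)n$.

\begin{cor}\label{cor:expander}
A large-set expander satisfying \textup{(G1)} and \textup{(G2)} also satisfies \textup{(G3)}, and every balanced walk on it has cutoff at time $\tent$.
\end{cor}

The weights may be chosen by an adversary who sees the graph. Theorem~\ref{thm:main} will follow from a statement on general chains, which allows growing degrees. Put $\HH:=\max\{1,H_1\}$, so that $\hh\le\HH$, and
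\[
\xi_t:=\frac1\HH\Big(\log\frac1{P(X_t,X_{t+1})}+\big|\log (n\pi(X_t))\big|\Big).
\]
We say that the chain \emph{relaxes on the scale} $\TT=\TT_n\to\infty$ if, for all $C,\eps>0$,
\begin{equation}\label{eq:relax}
\sup\big\{\|\mu P^{\eps\TT}-\pi\|_{\TV}:\ \mu\text{ is a probability measure and }\mu\le e^{C\HH}\pi\big\}\to0 .
\end{equation}

\begin{theorem}[Cutoff for general chains]\label{thm:general}
Assume the following.
\begin{enumerate}
\item[(A1)] $\HH=o(\log n)$, and the variables $\xi_0$ are uniformly integrable in $n$.
\item[(A2)] For all $k\in\mathbb N$ and $\eta>0$ there is $C$ such that, for large $n$, $G$ has a $(k,ne^{-C\HH})$-sparse spanning subgraph $\Gamma$ with $\bP(X_0X_1\in E\setminus E(\Gamma))\le\eta$.
\item[(A3)] $\liminf_n\hh/\HH>0$.
\end{enumerate}
If the chain relaxes on the scale $\tent$, then it has cutoff at time $\tent$.
\end{theorem}

The stationary law need not be explicit. The part of (A1) concerning $\pi$ follows, by Markov's inequality, from a bound $\sum_x\pi(x)^2\le e^{O(\HH)}/n$ of the kind proved in \cite{BP}.

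Under quantitative hypotheses we can describe the cutoff window and treat every starting point. For a reduced path $\pat$ starting at $x$, define its \emph{Green length} and the associated first passage time by
\[
\ell(\pat):=-\log\bP_x(Y_t=\pat\text{ for some }t),\qquad \tau:=\min\{t:\ \ell(Y_t)\ge\log n\}.
\]

\begin{theorem}[Cutoff window]\label{thm:window}
Consider balanced walks on graphs of bounded degree, with $\liminf_n\gamma>0$. Assume that there is a constant $C_0\ge1$ such that $G$ is $(k,ne^{-C_0k})$-sparse for every $k\in\mathbb N$. Then there is $r=O((\log\log n)^2)$ such that, uniformly in $x\in V$ and $t\ge0$,
\begin{equation}\label{eq:passage}
\bP_x(\tau>t+r)-o(1)\ \le\ d_x(t)\ \le\ \bP_x(\tau>t-r)+o(1).
\end{equation}
Moreover, there is $\sigma=\Theta(1)$ such that, for $\lambda\in\mathbb R$ fixed and $t_\lambda:=\tent+\lambda\frac\sigma\hh\sqrt{\tent}$,
\begin{equation}\label{eq:gauss}
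\sum_x\pi(x)\,\Big|d_x(t_\lambda)-\frac1{\sqrt{2\pi}}\int_\lambda^\infty e^{-u^2/2}\,du\Big|\to0 .
\end{equation}
\end{theorem}

\subsubsection{\textbf{Applications to random graphs}}
We write $\PP$ for the law of a random graph, and w.h.p.\ for ``with probability tending to one''. In the next statement, the limits defining cutoff hold in $\PP$-probability.

\begin{theorem}\label{thm:random}
The lazy simple random walk has cutoff in each of the following cases.
\begin{enumerate}
\item[(a)] \emph{Inhomogeneous random graphs.} Let $\kappa\ge0$ be a symmetric, almost everywhere continuous and irreducible kernel on a separable metric probability space, as in \cite{BJR}, whose operator norm on $L^2$ exceeds $1$. Assume that $\bar\kappa\log(2+\bar\kappa)$ is integrable, where $\bar\kappa(s):=\int\kappa(s,\cdot)$. Give the vertices i.i.d.\ types $s_x$, and join $x,y$ independently with probability $\min\{1,\kappa(s_x,s_y)/n\}$. On the largest component, cutoff occurs at $\log n/h$ for a constant $h=h(\kappa)>0$.
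\item[(b)] \emph{Percolated pseudo-random graphs.} Take $d$-regular graphs whose non-trivial adjacency eigenvalues are $o(d)$ in absolute value. Keep each edge independently with probability $c/d$, where $c>1$. On the largest component, cutoff occurs at $\log n/h$ for a constant $h=h(c)>0$.
\item[(c)] \emph{Weakly sparse Chung--Lu graphs.} Join $x,y$ independently with probability $w_xw_y\log n/n$, where $M_0\le w_x\le(\log n)^{M_1}$ for constants $M_0>1$ and $M_1$. Cutoff occurs at $2\log n/\sum_x\pi(x)\log\deg x$.
\end{enumerate}
\end{theorem}

For a constant kernel, (a) is due to \cite{BLPS}. In the setting of (b), a logarithmic bound on the mixing time from a typical vertex was obtained in \cite{EMPS}. Part (c) is an undirected counterpart of \cite{BP}.

\begin{remark}
Local sparsity does not require independent edges. By Lemma~\ref{lem:robust}, given (G2), it holds under every law whose density with respect to $G(n,c/n)$ is at most $e^{O(n)}$. It therefore survives conditioning on exponentially unlikely events. By Lemma~\ref{lem:first}, the sparsity hypothesis of Theorem~\ref{thm:window} holds w.h.p.\ whenever each edge set $F$ is present with probability at most $(O(1)/n)^{|F|}$.

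Our hypotheses do exclude graphs with a positive density of small dense subgraphs. In particular, they do not cover the general model of \cite{HSS}, and we do not address Peres's conjecture on vertex-transitive expanders.
\end{remark}

\section{Proof outline and main ingredients}

\subsection{General strategy}

The entropy $H_t$ never exceeds $\log n$. We show that it grows at rate $\hh$ for as long as $X_t$ lies in a small set determined by $X_0$. Hence the walk must have left all such sets shortly after $\tent$, and \eqref{eq:relax} then completes the mixing. The lower bound on the mixing time is the usual entropic one, as in \cite{BLPS,BCS18}.

To obtain the growth, we show that a block $Y_{t,t+k}$ can almost be recovered from $X_0$ and $X_{t+k}$. In a sparse set, every short reduced path splits into an initial part which can be read off its first vertex and a final part which can be read off its last vertex. The initial part is predictable, and so it carries almost no information.

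Entropy increments are a classical tool \cite{KV}, and were used to prove cutoff on regular graphs in \cite{Oz,Alt}. On a tree, the splitting above is the idea behind Haagerup's inequality \cite{Haa}. Bordenave and Lacoin \cite{BL} brought such inequalities to the study of cutoff. They also combined a stopping time on the cover with the spectral gap, as we do for Theorem~\ref{thm:window}. The new point here is that counting edges is enough to carry the splitting from the cover down to the finite graph.

\subsection{Paths in sparse sets}

The following lemma is a fractional form of the classical relation between density and orientations \cite{Hak}.

\begin{lemma}\label{lem:maps}
Let $\Gamma$ be a finite simple graph in which $e(S)\le(1+1/k)|S|$ for every $S$. There are maps $\phi_0,\dots,\phi_k$ from its vertex set to itself with the following property. For every reduced path $(v_0,\dots,v_m)$ in $\Gamma$ with $m\le k$, there are $i\le k$ and $a\le m$ such that
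\[
v_j=\phi_i^{\,j}(v_0)\quad(0\le j\le a),\qquad v_j=\phi_i^{\,m-j}(v_m)\quad(a\le j\le m).
\]
\end{lemma}

\begin{proof}
Take $k$ copies of each edge and $k+1$ copies of each vertex. A set $F$ of edges covers at least $k|F|/(k+1)$ vertices. By Hall's theorem, the edge copies can therefore be matched to distinct copies of their endpoints.

Identifying the copies gives a bipartite multigraph between edges and vertices, in which edges have degree $k$ and vertices have degree at most $k+1$. By K\"onig's theorem it is a union of $k+1$ matchings. If the $i$-th matching pairs $u$ with the edge $uv$, set $\phi_i(u)=v$. If it leaves $u$ unmatched, set $\phi_i(u)=u$.

Each edge of $\Gamma$ is missed by exactly one matching. A path of length at most $k$ thus has all its edges covered by some matching $i$. Each of its steps is then either \emph{up}, meaning $\phi_i(v_j)=v_{j+1}$, or \emph{down}, meaning $\phi_i(v_{j+1})=v_j$. A down step followed by an up step would give $v_j=v_{j+2}$. Hence all up steps come first.
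\end{proof}

\section{Tools}

\subsection{Recovering a block of the trajectory}\label{sec:coding}

In this subsection we assume (A1). Fix a block length $k$ and define
\[
J_t:=\log\frac{\pi(X_{t+k})}{\pi(X_t)\,q_k(Y_{t,t+k})}.
\]
This is minus the logarithm of the conditional probability of $Y_{t,t+k}$ given $X_{t+k}$. We have
\[
\bE[J_t]=\tH_k,\qquad 0\le J_t\le\HH\,(\xi_t+\dots+\xi_{t+k}).
\]
By (A1), there is a non-decreasing function $\omega$ with $\omega(0^+)=0$, independent of $n,k,t$, such that
\begin{equation}\label{eq:ui}
\bE[J_t;A]\le k\HH\,\omega(\bP(A))\qquad\text{for every event }A.
\end{equation}

\begin{lemma}\label{lem:coding}
Let $Z$ be either $(X_0,X_{t+k})$ or $Y_{t+k}$. Let $\cL(Z)$ be a set of at most $N\ge1$ reduced paths, determined by $Z$. Then
\[
\bE[J_t;\,Y_{t,t+k}\in\cL(Z)]-\log(2N)
\]
is a lower bound on $H_{t+k}-H_t$ in the first case, and on $\tH_{t+k}-\tH_t$ in the second.
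\end{lemma}

\begin{proof}
Let $U:=Y_{t,t+k}$. In both cases the increment equals $\tH_k-H(U\mid Z)$. In the first case this follows from
\[
H_t+\tH_k=H(U\mid X_0)=H_{t+k}+H(U\mid Z).
\]
In the second case it follows from the same computation for $H(Y_t,U\mid X_0)$, because $(Y_t,U)$ and $(Y_{t+k},U)$ determine each other.

For any sub-probability kernel $R$, we have $H(U\mid Z)\le\bE[-\log R(U\mid Z)]$. Take $R(\pat\mid Z)=\frac12\bP(U=\pat\mid X_{t+k})+\frac1{2N}\mathbf 1\{\pat\in\cL(Z)\}$. This gives $H(U\mid Z)\le\log(2N)+\bE[J_t;U\notin\cL(Z)]$, as required.
\end{proof}

Fix $\zeta>0$ and put $\theta:=e^{-\zeta k\HH}$. A reduced path $\pat$ from $u$ to $v$ is \emph{heavy} if $\pi(u)q_s(\pat)\ge\theta^2\pi(v)$ for some $s\le k$. For each $s$, the numbers $\pi(u)q_s(\pat)$, summed over all paths ending at $v$, add up to $\pi(v)$. Therefore
\begin{equation}\label{eq:heavy}
\text{at most }(k+1)\theta^{-2}\text{ heavy paths end at any given vertex.}
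\end{equation}

\begin{lemma}\label{lem:predict}
Let $\mathcal C$ be a set of at most $(k+1)^2$ reduced paths starting at $X_t$, determined by $X_0,\dots,X_t$. The probability that some initial segment of $Y_{t,t+k}$ belongs to $\mathcal C$ and is not heavy is at most
\[
\eps_k:=(k+1)^3e^{-\zeta k}+(k+1)\sup_n\bP(\xi_0>\zeta k/2).
\]
Moreover, $\eps_k\to0$ as $k\to\infty$.
\end{lemma}

\begin{proof}
A walk on a tree visits every vertex of the geodesic between its endpoints. So every initial segment of $Y_{t,t+k}$ equals $Y_{t,t+s}$ for some $s\le k$.

Outside an event whose probability is at most the second term of $\eps_k$, we have $\pi(X_{t+s})/\pi(X_t)\le1/\theta$ for all $s\le k$. If this holds and $\pat=Y_{t,t+s}$ is not heavy, then $q_s(\pat)<\theta$. By the Markov property, a union bound over the pairs $(\pat,s)$ with $\pat\in\mathcal C$ and $q_s(\pat)<\theta$ gives the first term. Finally, $\eps_k\to0$ by uniform integrability.
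\end{proof}

A first consequence is that $\hh$ is a local quantity.

\begin{lemma}\label{lem:local}
Under \textup{(A1)}, $\displaystyle\lim_{k\to\infty}\sup_n\ \HH^{-1}\big(\tH_k/k-\hh\big)=0$.
\end{lemma}

\begin{proof}
The path $Y_{t,t+k}$ first retraces $Y_t$ backwards, and then follows a final segment of $Y_{t+k}$. There are at most $k+1$ candidates for each part, and those for the first part are determined by the past.

Let $\cL(Y_{t+k})$ consist of the reduced paths formed by a heavy path followed by a final segment of $Y_{t+k}$ of length at most $k$. By \eqref{eq:heavy}, it has at most $(k+1)^2\theta^{-2}$ elements. By Lemma~\ref{lem:predict}, it contains $Y_{t,t+k}$ with probability at least $1-\eps_k$. Lemma~\ref{lem:coding} and \eqref{eq:ui} give
\[
\tH_{t+k}-\tH_t\ge\tH_k-k\HH\big(\omega(\eps_k)+2\zeta\big)-\log\big(2(k+1)^2\big).
\]
Averaging over $t=0,k,2k,\dots$ bounds $k\hh$ from below by the right-hand side. Let $k\to\infty$ and then $\zeta\to0$.
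\end{proof}

\subsection{Entropy production in small sets}

The next estimate is the core of the paper. For $C>0$, consider the event
\[
\cS_t:=\{P^t(X_0,X_t)\ge e^{C\HH}/n\}.
\]

\begin{prop}\label{prop:production}
Assume \textup{(A1)} and \textup{(A2)}, and let $\zeta>0$. There is $k$ such that, for every sufficiently large $C$, all large $n$ and all $t\ge0$,
\[
H_{t+k}-H_t\ge\bE[J_t;\cS_t]-3\zeta k\HH .
\]
\end{prop}

\begin{proof}
Choose $k$ such that $\omega(2\eps_k)+k^{-1}\log(2(k+1)^3)\le\zeta$. Then choose $\eta$ and $B$ such that $k\eta+k\sup_n\bP(\xi_0>B)\le\eps_k$. Let $\Gamma$ be the subgraph given by (A2), with constant $C'$.

For $x\in V$, let $S(x)$ be the set of vertices which can be reached from $\{y:P^t(x,y)\ge e^{C\HH}/n\}$ by at most $k$ transitions, each of probability at least $e^{-B\HH}$. If $C$ is large, then
\[
|S(x)|\le(k+1)\,e^{kB\HH}\,ne^{-C\HH}\le ne^{-C'\HH}.
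\]
So Lemma~\ref{lem:maps} applies to the subgraph of $\Gamma$ induced by $S(x)$. We fix the corresponding maps for each $x$.

Outside an event of probability $\eps_k$, the transitions between times $t$ and $t+k$ have probability at least $e^{-B\HH}$ and cross only edges of $\Gamma$. If $\cS_t$ also holds, then $Y_{t,t+k}$ lies in the subgraph of $\Gamma$ induced by $S(X_0)$. By Lemma~\ref{lem:maps}, it splits into two parts. The first is one of at most $(k+1)^2$ paths determined by $(X_0,X_t)$. The second is one of at most $(k+1)^2$ paths determined by $(X_0,X_{t+k})$. By Lemma~\ref{lem:predict}, the first part is heavy, outside a further event of probability $\eps_k$.

By \eqref{eq:heavy}, there is therefore a list $\cL(X_0,X_{t+k})$ of at most $(k+1)^3\theta^{-2}$ paths such that
\[
\bP\big(\cS_t,\ Y_{t,t+k}\notin\cL(X_0,X_{t+k})\big)\le2\eps_k .
\]
The claim follows from Lemma~\ref{lem:coding} and \eqref{eq:ui}.
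\end{proof}

\subsection{Properties of random graphs}

We record two first moment estimates. In both, $G$ is a random graph on $n$ vertices which need not be connected.

\begin{lemma}\label{lem:first}
Suppose that $\PP(F\subset E)\le(D/n)^{|F|}$ for every set $F$ of pairs, where $D=D_n\ge1$. Then w.h.p.\ $G$ is $(k,n(e^3D)^{-4k})$-sparse for every $k\in\mathbb N$.
\end{lemma}

\begin{proof}
Let $\Lambda:=e^3D$. For a given size $s$, it suffices to consider the largest $k$ with $s/n\le\Lambda^{-4k}$. Put $j:=\lfloor s/k\rfloor+1$. The probability that some set of size $s$ spans $s+j$ edges is at most
\[
\Big(\frac{en}s\Big)^s\Big(\frac{esD}{n}\Big)^{s+j}=(e^2D)^s(eD)^j\Big(\frac sn\Big)^j .
\]
Now $(s/n)^{j/2}\le\Lambda^{-2kj}\le\Lambda^{-s-j}$. So the bound is at most $e^{-s}(s/n)^{1/2}$, and its sum over $s$ is $o(1)$.
\end{proof}

\begin{lemma}\label{lem:robust}
Suppose that there are a constant $C$ and numbers $p_{xy}\ge0$ such that, uniformly in $F$ and $S$,
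\[
\PP(F\subset E)\le e^{Cn}\prod_{xy\in F}p_{xy},\qquad\sum_{x,y\in S}p_{xy}\le C\frac{|S|^2}n+o(n).
\]
For all $k$ and $\eta>0$ there is $\delta>0$ such that, w.h.p., $G$ can be made $(k,\delta n)$-sparse by deleting at most $\eta n$ vertices.
\end{lemma}

\begin{proof}
Call $S$ \emph{dense} if $e(S)>(1+1/k)|S|$. Take a maximal family of disjoint dense sets of size at most $\delta n$. If their union has at most $\eta n$ vertices, delete it. Otherwise we can group them into $m:=\lfloor\eta/(3\delta)\rfloor$ disjoint dense sets, with sizes in $[\delta n,2\delta n]$.

For a set of size $s$ in this range, $\sum p_{xy}\le3C\delta s$ when $n$ is large. Let $j:=\lceil(1+1/k)s\rceil$. The sum of $\prod_Fp_{xy}$ over all sets $F$ of $j$ pairs inside it is at most $(3C\delta s)^j/j!\le(3eC\delta)^{(1+1/k)s}$, for small $\delta$. There are at most $(e/\delta)^s$ vertex sets of size $s$. The second alternative thus has probability at most
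\[
e^{Cn}\Big(n\,(C'\delta^{1/k})^{\delta n}\Big)^m ,
\]
where $C'$ does not depend on $\delta$. For small $\delta$ we have $m\delta\ge\eta/4$, and this bound tends to $0$.
\end{proof}

\section{Typical mass of random walk trajectories}

Suppose that the chain relaxes on the scale $\TT$. Applying \eqref{eq:relax} to $\nu+(1-\nu(V))\pi$ shows that
\begin{equation}\label{eq:sub}
\|\nu P^s-\nu(V)\pi\|_1\to0
\end{equation}
uniformly over $s\ge\eps\TT$ and over sub-probability measures $\nu\le e^{C\HH}\pi$.

\begin{lemma}[Law of large numbers]\label{lem:lln}
Assume \textup{(A1)} and that the chain relaxes on the scale $\TT$. For fixed $k$, uniformly in $m\le3\TT$,
\[
\bE\Big|\sum_{j<m}J_{jk}-m\tH_k\Big|=o(\HH\TT).
\]
\end{lemma}

\begin{proof}
The variables $J_0/\HH$ are uniformly integrable. So it suffices to show that, for fixed $B$, the sum of the variables $\min\{J_{jk}/(B\HH),1\}$ has variance $o(\TT^2)$.

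Consider two blocks separated by a time $s\ge\eps\TT$. By the Markov property, the covariance of the corresponding variables has the form $\cov(g(X_0),g'(X_s))$ with $0\le g,g'\le1$. This is $o(1)$ by \eqref{eq:sub}, applied with $\nu=g\pi$. There are $O(\eps\TT^2)$ other pairs, and $\eps$ is arbitrary.
\end{proof}

For $C>0$, define
\[
\cB_T:=\{P^T(X_0,X_T)>e^{3C\HH}\pi(X_T)\}.
\]
Split $P^T(x,\cdot)$ according to this event and apply \eqref{eq:sub} to the part with small density. This gives, for fixed $C$ and $\eps$,
\begin{equation}\label{eq:finish}
\bar d(T+\eps\TT)\le\bP(\cB_T)+o(1).
\end{equation}
The next result limits the time for which $\cB_T$ can remain likely.

\begin{prop}\label{prop:budget}
Assume \textup{(A1)}, \textup{(A2)} and that the chain relaxes on the scale $\TT$. For every $\zeta>0$ there is $C$ such that, for large $n$ and all integers $0\le T_1\le T_2\le2\TT$,
\[
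\hh\,T_1\,\bP(\cB_{T_1})+\hh\,(T_2-T_1)\,\bP(\cB_{T_2})\le\log n+9\zeta\HH\TT .
\]
\end{prop}

\begin{proof}
We first show that, for $t\le T$,
\begin{equation}\label{eq:back}
\bP(\cB_T\setminus\cS_t)\le\bP(\xi_0>C)+e^{-C}.
\end{equation}
If $\cS_t$ fails and $\xi_t\le C$, then $P^t(X_0,X_t)\le e^{2C\HH}\pi(X_t)$. Fix $X_0=x$. The set $A:=\{z:P^T(x,z)>e^{3C\HH}\pi(z)\}$ satisfies $\pi(A)\le e^{-3C\HH}$. Hence
\[
\bP_x\big(P^t(x,X_t)\le e^{2C\HH}\pi(X_t),\ X_T\in A\big)\le e^{2C\HH}\sum_y\pi(y)P^{T-t}(y,A)\le e^{-C},
\]
which proves \eqref{eq:back}.

Take $k$ as in Proposition~\ref{prop:production}, and take $C$ large. By \eqref{eq:back} and \eqref{eq:ui},
\[
H_{t+k}-H_t\ge\bE[J_t;\cB_T]-4\zeta k\HH\qquad(t\le T).
\]
Sum this over the multiples $t<T_2$ of $k$, taking $T=T_1$ when $t<T_1$ and $T=T_2$ otherwise. The left-hand side is at most $\log n$. On the right-hand side, Lemma~\ref{lem:lln} lets us replace each of the two sums of $J_t$ by its mean, at a cost $o(\HH\TT)$. Since $\tH_k\ge k\hh$, the claim follows.
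\end{proof}

In the rest of this section we work under the hypotheses of Theorem~\ref{thm:window}. We write $\Delta$ for the degree bound. The constants $c,C>0$ do not depend on $n$ and may change from line to line.

\begin{lemma}\label{lem:green}
There is $\rho<1$ such that the following hold for large $n$.
\begin{enumerate}
\item[(a)] $q_t(\pat)\le C\rho^t$ for all $t$ and $\pat$. Hence $\bP_x(|Y_t|\le m)\le C\Delta^m\rho^t$.
\item[(b)] The function $\ell$ is additive along reduced paths, and $\ell(\pat)\ge c|\pat|-C$. If $\ell(\pat)$ is finite, then $\ell(\pat)\le C|\pat|$.
\item[(c)] The sum of $e^{-\ell(\pat)}$ over the reduced paths from $x$ of length at most $m$ is at most $C(m+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ be a finite set of vertices of the cover, and let $f(y)^2$ be the number of its elements above $y\in V$. For an edge $yz$ of $G$, the quantity $(f(y)-f(z))^2\le|f(y)^2-f(z)^2|$ is at most the number of edges of $\partial A$ above $yz$. So $\cE(f)\le C|\partial A|/n$. If $|A|\le\sqrt n$, then $\var_\pi f\ge c|A|/n$, and the spectral gap gives $|\partial A|\ge c|A|$.

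A larger set $A$ can be split into pieces of size at most $\sqrt n$ by removing $O(|A|/\sqrt n)$ edges. To see this, root each of its components and repeatedly cut off a minimal subtree with at least $\sqrt n/(2\Delta)$ vertices. Thus $|\partial A|\ge c|A|$ for every finite $A$.

By Cheeger's inequality, the Dirichlet form of the lifted walk is at least $c\|f\|^2$ on $\ell^2(W)$. A lazy kernel satisfies
\begin{equation}\label{eq:lazy}
\|Pf\|^2\le\langle f,Pf\rangle=\|f\|^2-\cE(f),
\end{equation}
because $2P-I$ is a contraction. So the lifted kernel has norm at most some $\rho<1$, which proves (a).

Additivity of $\ell$ follows from the strong Markov property on the tree. By (a), $e^{-\ell(\pat)}\le\sum_{t\ge|\pat|}C\rho^t$. If $\pat$ can be reached, then each of its steps has probability at least $c$. This proves (b).

The sum in (c) is at most $\sum_t\bP_x(|Y_t|\le m)\le\sum_t\min\{1,C\Delta^m\rho^t\}$.
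\end{proof}

The identification of the mean in the next result is the equality between entropy and Green speed, known for groups from \cite{BHM}. Let $\Phi$ be the standard normal distribution function.

\begin{prop}[Central limit theorem]\label{prop:clt}
We have $\hh\ge c$, and there is $\sigma\in[\hh,C]$ such that, for every $z\in\mathbb R$ and every $t=t_n\to\infty$,
\[
\sum_x\pi(x)\,\Big|\bP_x\big(\ell(Y_t)\le\hh t+z\sigma\sqrt t\big)-\Phi(z)\Big|\to0 .
\]
\end{prop}

\begin{proof}
By Lemma~\ref{lem:green}(a), $\hh\ge\log(1/\rho)$. Extend the stationary chain to negative times, and put
\[
L_s^{(j)}:=\ell(Y_{s-j,s+1})-\ell(Y_{s-j,s}).
\]
This is a bounded function of $X_s$, $X_{s+1}$ and the last edge of $Y_{s-j,s}$. That edge is the same for all $j'\ge j$, unless $Y_{s-j',s}$ is trivial for some $j'\ge j$, which has probability at most $C\rho^j$. So $L_s:=\lim_jL_s^{(j)}$ defines a bounded stationary sequence with $\bP(L_s\ne L_s^{(j)})\le C\rho^j$. Since $\ell(Y_t)=\sum_{s<t}L_s^{(s)}$, the difference $\ell(Y_t)-\sum_{s<t}L_s$ is bounded in $L^1$.

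Next, $q_t\le e^{-\ell}$, Jensen's inequality and Lemma~\ref{lem:green}(c) give
\[
0\le\tH_t-\bE[\ell(Y_t)]=\bE\log\frac{e^{-\ell(Y_t)}}{q_t(Y_t)}\le\log(C(t+1)).
\]
Hence $\bE[L_0]=\hh$.

By \eqref{eq:lazy}, functions of the trajectory on time intervals at distance $j$ have correlation at most $(1-\gamma)^{j/2}$. It follows that $|\cov(L_0,L_s)|\le Ce^{-cs}$. So $\var(\sum_{s<m}L_s)=\sigma^2m+O(1)$ for some $\sigma\le C$. The jump chain is stationary and independent of the variables $I_s:=\mathbf 1\{X_{s+1}\ne X_s\}$, which are independent fair bits. Therefore $\bE[L_s\mid(I_u)_u]=2\hh I_s$, and $\sigma\ge\hh$.

Finally we use Bernstein's blocks. Put $j:=\lfloor t^{1/8}\rfloor$. Divide $[0,t)$ into blocks of length $\lfloor t^{1/4}\rfloor$, each preceded by a gap of length $3j$. The gaps and the last incomplete block contribute a variance $o(t)$. Inside the blocks we may replace $L_s$ by $L_s^{(j)}$, outside an event of probability $o(1)$.

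The resulting block sums depend on time intervals at distance at least $j$ from each other and from time $0$. Their joint characteristic function thus factorizes up to an error $O(te^{-cj})$. Each block sum is $O(t^{1/4})$, so Lindeberg's theorem gives the normal limit under $\bP$. For any event depending on these sums, the conditional probability given $X_0$ has variance $O(e^{-cj})$. This gives the stated form.
\end{proof}

\section{Proofs}

\subsection{Proof of Theorem \ref{thm:general}}

We apply the previous section with $\TT=\tent$. By (A1) and (A3), $\TT\to\infty$ and $\HH\TT=O(\log n)$.

\subsubsection*{\textbf{Lower bound}}
Let $T:=\lfloor(1-\beta)\tent\rfloor$. By Lemma~\ref{lem:local} and (A3), we can fix $k$ such that $\tH_k/k\le(1+\beta/2)\hh$ for large $n$. Let $m:=\lfloor T/k\rfloor$.

The probability $P^T(X_0,X_T)$ is at least the product of the masses of the first $m$ blocks and of the probabilities of the remaining transitions. By Lemma~\ref{lem:lln},
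\[
\log\frac{P^T(X_0,X_T)}{\pi(X_T)}\ge\log\frac1{\pi(X_0)}-\sum_{j<m}J_{jk}-O_{\bP}(\HH)\ge\Big(\frac\beta2-o_{\bP}(1)\Big)\log n .
\]
Since $\bar d(T)=\bE[(1-\pi(X_T)/P^T(X_0,X_T))^+]$, we get $\bar d(T)\to1$. We also get $\bP(\cB_T)\to1$ for every fixed $C$.

\subsubsection*{\textbf{Upper bound}}
Fix $\beta,\zeta\in(0,1)$. Apply Proposition~\ref{prop:budget} with $T_1=\lfloor(1-\zeta)\tent\rfloor$ and $T_2=\lfloor(1+\beta/2)\tent\rfloor$. We have just shown that $\bP(\cB_{T_1})\to1$. Dividing by $\log n$ gives
\[
1-\zeta+\frac\beta2\limsup_n\bP(\cB_{T_2})\le1+9\zeta\limsup_n\frac\HH\hh .
\]
By \eqref{eq:finish}, $\limsup_n\bar d((1+\beta)\tent)=O(\zeta/\beta)$. Let $\zeta\to0$. \qed

\subsection{Proof of Theorem \ref{thm:main}: the product condition}

For a balanced walk, $\max\{1,\frac12\deg x\}\le W(x)\le M\deg x$. Under (G2) it follows that $W(V)=\Theta(n)$, that $\HH=O(1)$, and that $\xi_0\le O(1)+2\log\deg X_0$. Hence (A1) holds. Each edge is crossed at a given step with probability $O(1/n)$, so (G1) gives (A2). Condition (A3) is contained in Proposition~\ref{prop:entropy}, which we prove first.

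\begin{proof}[Proof of Proposition~\ref{prop:entropy}]
Fix $t$, and put $D(x,y):=\|P^t(y,\cdot)-P^{t+1}(x,\cdot)\|_{\TV}$. The increment $H_{t+1}-H_t$ is the mutual information between $X_1$ and $X_{t+1}$ given $X_0$. By Pinsker's inequality it is at least $2\,\bE[D(X_0,X_1)]^2$. By laziness and the triangle inequality,
\[
\bE[D(X_0,X_1)]\ge\sum_{x,y}\frac{W(x,y)}{2W(V)}\,\|P^t(x,\cdot)-P^t(y,\cdot)\|_{\TV}\ge\frac{|E|-\Sigma}{2W(V)},
\]
where $\Sigma:=\sum_{xy\in E}\sum_z\min\{P^t(x,z),P^t(y,z)\}$.

We claim that $\Sigma\le(1+o(1))n$. Fix $k$, $\eta$ and $\theta\in(0,1)$, and let $\Gamma$ be the subgraph given by (G1). The deleted edges contribute at most $\eta n$. By stationarity, $\sum_xP^t(x,z)\le W(z)$. So for $u\ge\theta$, the set $S_{z,u}:=\{x:P^t(x,z)>u\}$ has at most $W(z)/\theta=o(n)$ elements, and
\[
\sum_z\int_\theta^1e_\Gamma(S_{z,u})\,du\le\Big(1+\frac1k\Big)\sum_{z,x}P^t(x,z)=\Big(1+\frac1k\Big)n .
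\]
The levels below $\theta$ contribute at most
\[
\sum_x\deg x\sum_z\min\{P^t(x,z),\theta\}\le2W(V)\,\bE\min\Big\{1,\frac\theta{P^t(X_0,X_t)}\Big\}\le2W(V)\Big(\sqrt\theta+\frac{2t\HH}{\log(1/\theta)}\Big),
\]
where we used Markov's inequality and $H_t\le t\HH$. Letting $\theta,\eta\to0$ and $k\to\infty$ proves the claim.

By (G3), we conclude that $\liminf_n(H_{t+1}-H_t)\ge c$ for some $c>0$ independent of $t$. Since $\tH_k\ge H_k$, Lemma~\ref{lem:local} gives $\liminf_n\hh\ge c$. Also, $\hh\le\HH=O(1)$.

For the lazy simple random walk, $\tH_k$ is the $\pi$-average of a uniformly integrable function of a ball of bounded radius. It therefore converges under local convergence, and so does $\hh$ by Lemma~\ref{lem:local}.
\end{proof}

We now observe that
\begin{equation}\label{eq:gaprelax}
\text{if }\gamma(a)\TT\to\infty\text{ for every }a>0,\text{ then the chain relaxes on the scale }\TT .
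\end{equation}
Indeed, let $|f|\le1$. If $\var_\pi(P^sf)\ge a$, then the same holds at all earlier times, and \eqref{eq:lazy} gives $s\gamma(a)\le1$. So $\var_\pi(P^{\eps\TT}f)\to0$ uniformly in $f$. For $\mu\le K\pi$ we have $|\mu P^sf-\pi f|\le K\var_\pi(P^sf)^{1/2}$. Since $\HH$ is bounded, \eqref{eq:gaprelax} follows.

By Theorem~\ref{thm:general}, this proves (i)$\Rightarrow$(ii). The implication (ii)$\Rightarrow$(iii) is trivial.

Assume now that the walk is reversible and has cutoff at time $t_n$. Its spectrum is non-negative, so Jensen's inequality gives, for non-constant $|f|\le1$,
\[
2\bar d(t)\ge\cov(f(X_0),f(X_t))\ge\var_\pi f\,\Big(1-\frac{\cE(f)}{\var_\pi f}\Big)^t .
\]
Taking $t=2t_n$ shows that $\gamma(a)t_n\to\infty$ for every $a>0$. It remains to prove that $t_n=O(\log n)$.

Suppose that $t_n/\log n\to\infty$ along a subsequence. By \eqref{eq:gaprelax}, Proposition~\ref{prop:budget} applies with $\TT=t_n$, $T_1=0$ and $T_2=\lfloor t_n/4\rfloor$. It gives $\bP(\cB_{T_2})\le O(\zeta)+o(1)$. Since $\zeta$ is arbitrary, \eqref{eq:finish} yields $\bar d(t_n/2)\to0$ along the subsequence. This contradicts cutoff at $t_n$. \qed

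\begin{proof}[Proof of Corollary~\ref{cor:expander}]
Remove from a spanning tree of $G$ a vertex $v$ which leaves components of size at most $n/2$. Some union $A$ of these components satisfies $n/4\le|A|\le3n/4$, and $|\partial A|\le\deg v+|E|-n+1$. Since $\deg v=o(n)$, large-set expansion gives (G3).

Let $|f|\le1$ with $\var_\pi f\ge a$, and put $A_u:=\{f>u\}$. Then $a\le2\int_{-1}^1\pi(A_u)\pi(A_u^c)\,du$. So $\pi(A_u)\pi(A_u^c)\ge a/8$ on a set of $u$ of Lebesgue measure at least $a$. For such $u$, (G2) shows that $A_u$ and $A_u^c$ both contain a positive fraction of the vertices. Hence $|\partial A_u|\ge bn$, where $b>0$ does not depend on $f$, $u$ or $n$. Therefore
\[
\sqrt{2\cE(f)}\ge\bE|f(X_1)-f(X_0)|\ge\int_{-1}^1\frac{|\partial A_u|}{2W(V)}\,du\ge\frac{abn}{2W(V)} .
\]
So $\gamma(a)$ is bounded away from zero, and Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm:window}: cutoff window}

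Fix $x$. All estimates below are uniform in $x$. Let $u:=\lceil C_1\log\log n\rceil$ and $r:=\lceil C_2(\log\log n)^2\rceil$, where first $C_1$ and then $C_2$ are chosen large. For $L\le\log n$, let $A(L)$ be the set of endpoints of the reduced paths from $x$ with $\ell\le L$. These paths have length $O(\log n)$, so Lemma~\ref{lem:green}(c) gives
\begin{equation}\label{eq:volume}
|A(L)|\le Ce^L\log n .
\end{equation}

\subsubsection*{\textbf{Lower bound}}
Let $L:=\log n-3\log\log n$. By \eqref{eq:volume}, $\pi(A(L))=o(1)$, and hence
\begin{equation}\label{eq:lowerwindow}
d_x(t)\ge\bP_x(\ell(Y_t)\le L)-o(1).
\end{equation}
By Lemma~\ref{lem:green}(a), with probability $1-o(1)$ the path $Y_{t,t+r}$ has length at least $cr$ and retraces fewer than $u$ edges of $Y_t$. In that case $\ell(Y_{t+r})\ge\ell(Y_t)+3\log\log n$, by Lemma~\ref{lem:green}(b). Thus $\tau>t+r$ implies $\ell(Y_t)\le L$, outside an event of probability $o(1)$. This proves the first inequality in \eqref{eq:passage}.

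\subsubsection*{\textbf{Upper bound}}
By Lemma~\ref{lem:green}, we have $|Y_\tau|\le C\log n$ and $\bP_x(\tau>\log^2n)=o(1)$. Let $k_0:=\lceil2\log\log n\rceil$, and let $k$ range over the values $2^ik_0\le C\log n$. Put $S_k:=A(\log n-2C_0k)$. By \eqref{eq:volume}, $|S_k|\le ne^{-C_0k}$. So Lemma~\ref{lem:maps} provides $k+1$ maps on $S_k$. There are $O(\log n)$ maps in total.

Call a possible value of $Y_\tau$ \emph{nice} if it has no subpath $(v,\phi(v),\dots,\phi^u(v))$, where $\phi$ is one of these maps. If $Y_\tau$ is not nice, then $Y_{s,s'}=(X_s,\phi(X_s),\dots,\phi^u(X_s))$ for some $\phi$, some $s\le\tau$ and some $s'\ge s+u$. By Lemma~\ref{lem:green}(a) and a union bound,
\[
\bP_x(Y_\tau\text{ is not nice})\le o(1)+C\rho^u\log^3n=o(1).
\]

We now count the nice paths $(v_0,\dots,v_m)$ with a given endpoint $v_m$. Their Green length is at most $\log n+C$. By Lemma~\ref{lem:green}(b), there is a constant $K\in\mathbb N$ such that $v_{m-j}\in S_k$ whenever $j\ge Kk$.

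We reconstruct the path backwards. There are $O(\log n)$ choices for $m$, and at most $\Delta^{Kk_0}$ choices for the last $Kk_0$ steps. For each $k$, the portion $Kk\le j\le2Kk$ consists of at most $K$ segments of length at most $k$, all inside $S_k$. By Lemma~\ref{lem:maps} and niceness, each segment makes fewer than $u$ up steps for one of the maps, followed only by down steps. Given its last vertex, there are therefore at most $(k+1)\Delta^u$ choices for it.

There are $O(\log\log n)$ segments. So at most $N:=\exp(C(\log\log n)^2)$ nice paths end at any given vertex. Each of them is visited with probability at most $1/n$, by the definition of $\tau$. Hence
\[
\nu_s(y):=\bP_x(\tau=s,\ Y_\tau\text{ is nice},\ X_\tau=y)\le CN\pi(y).
\]
By \eqref{eq:lazy}, $\|\nu_sP^{t-s}-\nu_s(V)\pi\|_1\le CN(1-\gamma)^{r/2}$ for $s\le t-r$. Summing over $s\le\min\{t-r,\log^2n\}$, we obtain
\[
d_x(t)\le\bP_x(\tau>t-r)+o(1)+CN(1-\gamma)^{r/2}\log^2n .
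\]
The last term is $o(1)$ if $C_2$ is large. This completes the proof of \eqref{eq:passage}.

\subsubsection*{\textbf{The profile}}
By \eqref{eq:lowerwindow} and \eqref{eq:passage},
\[
\bP_x(\ell(Y_{t_\lambda})\le L)-o(1)\le d_x(t_\lambda)\le\bP_x(\ell(Y_{t_\lambda-r})\le\log n)+o(1).
\]
We have $\log n-\hh t_\lambda=-\lambda\sigma\sqrt{\tent}$, while $r$ and $\log n-L$ are $o(\sqrt{\tent})$. By Proposition~\ref{prop:clt}, both sides tend to $\Phi(-\lambda)$ in $\pi$-probability. This is \eqref{eq:gauss}. \qed

\subsection{Proof of Theorem \ref{thm:random}: random graphs}

It suffices to verify the hypotheses of the deterministic results in probability, in the following sense. Each hypothesis is a countable list of statements of the form ``for some value of a parameter, an event $\mathcal A_n$ holds for all large $n$''. We require that, for each statement and each $\eps>0$, the parameter can be chosen so that $\liminf_n\PP(\mathcal A_n)\ge1-\eps$.

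Indeed, suppose that a conclusion failed by a fixed amount with probability at least $\eps$ along a subsequence. Allot the error $\eps2^{-i-2}$ to the $i$-th statement. We could then select realizations on which the conclusion fails and the first $i_n\to\infty$ events hold. This would contradict the deterministic result.

For (a) and (b) we use Corollary~\ref{cor:expander}. In both cases the whole graph converges locally in probability to a branching process, and the largest component has $(\rho+o_{\PP}(1))n$ vertices, where $\rho$ now denotes the survival probability. This component then converges locally to the process conditioned to survive. So $\hh$ converges to a positive constant, by Proposition~\ref{prop:entropy}.

\subsubsection*{\textbf{Part (a)}}
Local convergence is proved in \cite[Chapter 3]{vdH}, and the size of the largest component is given by \cite[Theorem 3.1]{BJR}.

Given its type $s$, the degree of a vertex is binomial with mean at most $\bar\kappa(s)$. It is thus dominated, in the increasing convex order, by a Poisson variable $N$ of mean $\bar\kappa(s)$. By assumption, $N\log N$ is integrable when $s$ is random. Applying the domination to the functions $(x\log x-K)^+$ and using Markov's inequality gives (G2).

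The expected number of edges with $\kappa(s_x,s_y)>D$ is at most $n\iint\kappa\mathbf 1\{\kappa>D\}$. Lemma~\ref{lem:first} applies to the remaining edges. This gives (G1).

The stability theorem \cite[Theorem 3.9]{BJR} states that for every $\eps>0$ there is $b>0$ with the following property. W.h.p., after adding or deleting any $bn$ or fewer edges, the largest component has between $(\rho-\eps)n$ and $(\rho+\eps)n$ vertices. In particular, the second largest component has size $o_{\PP}(n)$. Moreover, no $bn$ edges separate the largest component into two parts of size at least $3\eps n$. This is large-set expansion.

\subsubsection*{\textbf{Part (b)}}
The eigenvalue hypothesis forces $d\to\infty$. Exploring from two uniform vertices then shows that the percolated graph $G$ converges locally in probability to the Poisson branching process of mean $c$. We write $\rho(c)$ for its survival probability. The degrees are binomial with mean $c$, so (G2) holds.

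By the expander mixing lemma, the host graph has $d|A||B|/n+o(dn)$ ordered adjacent pairs in $A\times B$, uniformly in $A$ and $B$. So Lemma~\ref{lem:robust} and (G2) give (G1).

For expansion we use sprinkling, counting cuts as in \cite{LM}. Fix $a>0$ and choose $c'\in(1,c)$ with $\rho(c')\ge\rho(c)-a/8$. Write $G=G'\cup G''$, where $G'$ and $G''$ are independent percolations with parameters $c'/d$ and at least $(c-c')/d$. Let $U'\subset U$ be the sets of vertices in components of size at least $m$ in $G'$ and in $G$, respectively. For large fixed $m$, local convergence gives $|U\setminus U'|\le an/4$ w.h.p.

Condition on $G'$, and fix a spanning tree of each of its components in $U'$. A subset of $U'$ is determined by the tree edges it cuts and by the side of one vertex in each tree. So at most $2^{n/m}\sum_{j\le bn}\binom nj$ subsets $A\subset U'$ have at most $bn$ boundary edges in $G'$.

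If $|A|$ and $|U'\setminus A|$ are both at least $an/2$, then by the mixing lemma and Chernoff's bound, $G''$ has at least $b_0n$ edges between them, except with probability $e^{-b_0n}$. Here $b_0>0$ depends only on $a,c,c'$. Take $m$ large and $b<b_0$ small, and apply a union bound. We find that w.h.p.\ every partition of $U$ into two parts of size at least $an$ is crossed by at least $bn$ edges of $G$. Since $a$ is arbitrary and $m$ can be taken as large as we wish, the largest component has $(\rho(c)+o_{\PP}(1))n$ vertices and is a large-set expander.

\subsubsection*{\textbf{Part (c)}}
Write $w(A):=\sum_{x\in A}w_x$ and $s:=\min\{|A|,|A^c|\}$. The mean of $|\partial A|$ is
\[
\mu_A=w(A)w(A^c)\frac{\log n}n\ge M_0^2\,s\Big(1-\frac sn\Big)\log n .
\]
By Chernoff's bound, $\PP(|\partial A|\le\eps\mu_A)\le\exp(-(1-\eps+\eps\log\eps)\mu_A)$. Take $\eps$ small. Since $M_0>1$, we can apply a union bound over at most $2n^s$ sets for each $s\le\eps n$, and over $2^n$ sets for larger $s$. This shows that w.h.p.\ $|\partial A|\ge\eps\mu_A$ for every $A$.

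Also w.h.p., every degree is at most a constant times its mean. So $G$ is connected and its conductance is bounded below. By Cheeger's inequality, so is $\gamma$.

All degrees lie between $c\log n$ and $(\log n)^{O(1)}$. Hence $\HH=\Theta(\log\log n)$ and $\xi_0$ is bounded, which gives (A1). Lemma~\ref{lem:first}, with $D=(\log n)^{2M_1+1}$, gives (A2).

For fixed $k$, the walk backtracks during its first $k$ steps with probability $o(1)$. If it does not, its trajectory is determined by $Y_k$ and by the holding times. Thus $\tH_k=kH_1-o(\HH)$, and Lemma~\ref{lem:local} yields
\[
\hh=(1+o(1))H_1=\Big(\frac12+o(1)\Big)\sum_x\pi(x)\log\deg x .
\]
In particular, (A3) holds. Finally, the supremum in \eqref{eq:relax} with $\TT=\tent$ is $O(e^{C\HH}(1-\gamma)^{\eps\tent/2})=o(1)$. Theorem~\ref{thm:general} concludes the proof. \qed

\begin{thebibliography}{99}

\bibitem{ABS} Y.~Alimohammadi, C.~Borgs, A.~Saberi. Locality of random digraphs on expanders. \emph{Ann. Probab.} 51 (2023).

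\bibitem{Alt} D.~J.~Altschuler. Long-range expanders: construction and cutoff. arXiv:2609.14945.

\bibitem{BHP} R.~Basu, J.~Hermon, Y.~Peres. Characterization of cutoff for reversible Markov chains. \emph{Ann. Probab.} 45 (2017).

\bibitem{BS} A.~Ben-Hamou, J.~Salez. Cutoff for nonbacktracking random walks on sparse random graphs. \emph{Ann. Probab.} 45 (2017).

\bibitem{BLPS} N.~Berestycki, E.~Lubetzky, Y.~Peres, A.~Sly. Random walks on the random graph. \emph{Ann. Probab.} 46 (2018).

\bibitem{BP} A.~Bianchi, G.~Passuello. Mixing cutoff for simple random walks on the Chung--Lu digraph. arXiv:2402.15356.

\bibitem{BHM} S.~Blach\`ere, P.~Ha\"issinsky, P.~Mathieu. Asymptotic entropy and Green speed for random walks on countable groups. \emph{Ann. Probab.} 36 (2008).

\bibitem{BJR} B.~Bollob\'as, S.~Janson, O.~Riordan. The phase transition in inhomogeneous random graphs. \emph{Random Structures Algorithms} 31 (2007).

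\bibitem{BCS18} C.~Bordenave, P.~Caputo, J.~Salez. Random walk on sparse random digraphs. \emph{Probab. Theory Related Fields} 170 (2018).

\bibitem{BCS19} C.~Bordenave, P.~Caputo, J.~Salez. Cutoff at the ``entropic time'' for sparse Markov chains. \emph{Probab. Theory Related Fields} 173 (2019).

\bibitem{BL} C.~Bordenave, H.~Lacoin. Cutoff at the entropic time for random walks on covered expander graphs. arXiv:1812.06769.

\bibitem{CK} G.~Conchon-Kerjan. Cutoff for random lifts of weighted graphs. \emph{Ann. Probab.} 50 (2022).

\bibitem{DLP} J.~Ding, E.~Lubetzky, Y.~Peres. Total variation cutoff in birth-and-death chains. \emph{Probab. Theory Related Fields} 146 (2010).

\bibitem{EMPS} A.~Espuny D\'iaz, P.~Morris, G.~Perarnau, O.~Serra. Speeding up random walk mixing by starting from a uniform vertex. arXiv:2208.07462.

\bibitem{Haa} U.~Haagerup. An example of a non nuclear $C^*$-algebra, which has the metric approximation property. \emph{Invent. Math.} 50 (1979).

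\bibitem{Hak} S.~L.~Hakimi. On the degrees of the vertices of a directed graph. \emph{J. Franklin Inst.} 279 (1965).

\bibitem{Her} J.~Hermon. Cutoff for Ramanujan graphs via degree inflation. \emph{Electron. Commun. Probab.} 22 (2017).

\bibitem{HSaS} J.~Hermon, A.~\v{S}arkovi\'c, P.~Sousi. Cutoff for random walk on random graphs with a community structure. arXiv:2212.04469.

\bibitem{HSS} J.~Hermon, A.~Sly, P.~Sousi. Universality of cutoff for graphs with an added random matching. \emph{Ann. Probab.} 50 (2022).

\bibitem{vdH} R.~van der Hofstad. \emph{Random Graphs and Complex Networks, Volume 2}. Cambridge University Press, 2024.

\bibitem{KV} V.~A.~Kaimanovich, A.~M.~Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.} 11 (1983).

\bibitem{LPW} D.~A.~Levin, Y.~Peres. \emph{Markov Chains and Mixing Times}, second edition. American Mathematical Society, 2017.

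\bibitem{LP} E.~Lubetzky, Y.~Peres. Cutoff on all Ramanujan graphs. \emph{Geom. Funct. Anal.} 26 (2016).

\bibitem{LS} E.~Lubetzky, A.~Sly. Cutoff phenomena for random walks on random regular graphs. \emph{Duke Math. J.} 153 (2010).

\bibitem{LS2} E.~Lubetzky, A.~Sly. Explicit expanders with cutoff phenomena. \emph{Electron. J. Probab.} 16 (2011).

\bibitem{LM} M.~J.~Luczak, C.~McDiarmid. Bisecting sparse random graphs. \emph{Random Structures Algorithms} 18 (2001).

\bibitem{Oz} N.~Ozawa. An entropic proof of cutoff on Ramanujan graphs. \emph{Electron. Commun. Probab.} 25 (2020).

\bibitem{Sal} J.~Salez. Modern aspects of Markov chains: entropy, curvature and the cutoff phenomenon. arXiv:2508.21055.

\bibitem{SY} A.~Sly, S.~Yang. Cutoff for simple random walk on preferential attachment graphs. arXiv:2611.00717.

\end{thebibliography}

\end{document}
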